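\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand\cH{\mathcal H}
\newcommand\cV{\mathcal V}
\newcommand\cU{\mathcal U}
\newcommand\cL{\mathcal L}
\newcommand\ZZ{\mathcal Z}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Real zero locus and torsion locus]{On the real zero locus and the torsion locus of an admissible normal function}
\author{Claude}
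\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the torsion locus of an admissible normal function of weight at most $-3$ on a smooth complex algebraic variety is algebraic, and that so is the larger locus on which it splits over $\R$. The degrees of these loci are bounded by Chern numbers of the Hodge bundles, independently of the normal function.

In weights $-1$ and $-2$ the torsion locus need not be algebraic. There we bound the degree of the zero locus of $n\nu$ with the optimal exponent, and show that the torsion points of order at most $n$ lie on $O(n^\epsilon)$ subvarieties of the kind predicted by the Zilber--Pink conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a non-empty Zariski open subset of a connected complex manifold $\bar S$ of dimension $d$. Let $\cH$ be a polarizable, torsion-free variation of Hodge structure of weight $w<0$ on $S$, with coefficients in $A=\Z$ or $\R$. An \emph{admissible normal function} $\nu$, in the sense of M.~Saito~\cite{Saito}, is the class of an extension
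\begin{equation}\label{e.ext}
0\to\cH\to\cV\to A(0)\to 0
\end{equation}
of variations of mixed Hodge structure which are admissible relative to $\bar S$. (Admissibility includes quasi-unipotence of the local monodromy.) An integral $\nu$ determines three subsets
$$
\ZZ(\nu)\subset\ZZ_\Q(\nu)\subset\ZZ_\R(\nu)
$$
of $S$, on which the fiber of \eqref{e.ext} splits over $\Z$, $\Q$ and $\R$ respectively. These are the \emph{zero locus}, the \emph{torsion locus} and the \emph{real zero locus}. The last one also makes sense for real $\nu$.

Brosnan and Pearlstein~\cite{BP} proved that the closure of $\ZZ(\nu)$ in $\bar S$ is complex analytic. Their theorem exhibits $\ZZ_\Q(\nu)=\bigcup_{n\ge1}\ZZ(n\nu)$ as a countable union of analytic sets, while $\ZZ_\R(\nu)$ is a priori only real analytic. Our first result is the following.

\begin{theorem}\label{t.main}
Suppose that $w\le-3$. Then $\ZZ_\R(\nu)$ is a closed complex analytic subset of $S$, and its closure in $\bar S$ is complex analytic. If $\nu$ is integral, the same is true of $\ZZ_\Q(\nu)$, and for every compact $K\subset\bar S$ there is an $n\ge 1$ such that $\ZZ_\Q(\nu)\cap K=\ZZ(n\nu)\cap K$.
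\end{theorem}

Taking for $\bar S$ a smooth compactification and applying GAGA, we obtain:

\begin{corollary}\label{c.alg}
If $S$ is algebraic and $w\le-3$, then $\ZZ_\R(\nu)$ is a closed algebraic subset of $S$. If $\nu$ is integral, then $\ZZ_\Q(\nu)$ is algebraic too, and equals $\ZZ(n\nu)$ for some $n\geq 1$.
\end{corollary}

The condition $w\le -3$ holds for every family of higher Chow cycles in $\mathrm{CH}^p(X_s,m)$ with $m\ge2$ on smooth projective varieties $X_s$. In that case $w=-m-1$, and $\ZZ_\R(\nu)$ is the set where Beilinson's real regulator vanishes. The bound on $w$ cannot be relaxed. For the identity map of $\C^*=J(\Z(1))$, where $w=-2$, the two loci are the unit circle and the roots of unity. For the identity map of an elliptic curve, where $w=-1$, the torsion locus is countable and dense.

For the rest of the introduction, $\bar S$ is projective, $\bar S\setminus S$ is a simple normal crossing divisor, and $L$ is a very ample line bundle on $\bar S$. For a closed algebraic set $Z\subset S$ and $1\le c\le d$, put
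$$
\deg_c Z=\sum_j L^{d-c}\cdot\bar Z_j,
$$
where $Z_j$ runs over the irreducible components of $Z$ of codimension $c$. Thus $\deg_dZ$ is the number of isolated points of $Z$. Corollary~\ref{c.alg} has an effective form in which $\nu$ does not enter the bound.

\begin{theorem}\label{t.degree}
Suppose that $w\le-3$ and that the local monodromy of $\cH$ is unipotent. Let $\bar F^p$ be the canonical extension of $F^p\cH$ to $\bar S$, and put $\lambda=\sum_{p=w+2}^{-1}c_1(\bar F^p)$. Then, for every real admissible normal function $\nu$ and every $c$,
$$
\deg_c\ZZ_\R(\nu)\le\lambda^c\cdot L^{d-c}.
$$
\end{theorem}

For integral $\nu$, the sets $\ZZ(\nu)$ and $\ZZ_\Q(\nu)$ are unions of connected components of $\ZZ_\R(\nu)$, so they obey the same bound. Equality occurs for $w=-3$ and $c=1$ (Example~\ref{x.hesse}). We do not claim that the bound is optimal in the other cases. On a curve there is also a purely topological bound, with no unipotence assumption.

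\begin{corollary}\label{c.curve}
Let $S$ be a curve of genus $g$ with $q$ punctures, let $w\le-3$, and suppose that $\ZZ_\R(\nu)\ne S$. Then
$$
\#\ZZ_\R(\nu)\le C\max(0,2g-2+q),
$$
where $C$ depends only on the Hodge numbers of $\cH$. If $\cH$ has type $\{(-1,-2),(-2,-1)\}$, as it does for $K_2$ of a family of curves of any genus, one can take $C=1$.
\end{corollary}

The next two theorems hold in every weight. Put $\kappa=\max(0,w+3)$, so that $\kappa=2,1,0$ for $w=-1$, $w=-2$ and $w\le-3$ respectively.

\begin{theorem}\label{t.growth}
Let $\nu_1,\dots,\nu_m$ be integral admissible normal functions for $\cH$. There is a constant $C$ such that, for all $a\in\Z^m$ and all $c$,
$$
\deg_c\ZZ(a_1\nu_1+\dots+a_m\nu_m)\le C(1+|a|)^{\kappa c}.
$$
\end{theorem}

In particular $\deg_c\ZZ(n\nu)=O(n^{\kappa c})$. The exponent is attained by the projections $E^d\to E^c$, with $E$ an elliptic curve, and $(\C^*)^d\to(\C^*)^c$.

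These examples should be essentially the only source of infinitely many components. Call a closed irreducible subvariety $Y\subset S$ \emph{$\nu$-special} if
\begin{itemize}
\item[(a)] $Y\cap\ZZ_\Q(\nu)$ is Zariski dense in $Y$;
\item[(b)] on a resolution of $Y$ there is a subvariation $\cU\subset\cH_\Q$ with $F^{-1}\cU=\cU$ such that $\nu$ is torsion modulo $\cU$.
\end{itemize}
Condition (b) says that a multiple of $\nu$ is a section of a family of abelian varieties (if $w=-1$) or of algebraic tori (if $w=-2$). We allow $\cU=0$, in which case $Y\subset\ZZ_\Q(\nu)$.

\begin{theorem}\label{t.count}
Let $\nu$ be integral and let $\epsilon>0$. There is a constant $C$ such that, for every $n\ge1$, the set $\ZZ(\nu)\cup\ZZ(2\nu)\cup\dots\cup\ZZ(n\nu)$ is contained in the union of at most $Cn^\epsilon$ subvarieties which are $\nu$-special.
\end{theorem}

For example, let $S$ be a curve, let $\nu$ be non-torsion, and suppose that $\cH$ has no non-zero subvariation with $F^{-1}\cU=\cU$. Then $\nu$ has $O(n^\epsilon)$ torsion points of order at most $n$.

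The Zilber--Pink conjecture for mixed variations \cite[Conjecture~4.10]{BU} leads one to expect that finitely many $\nu$-special subvarieties cover $\ZZ_\Q(\nu)$. Corollary~\ref{c.alg} proves this for $w\le-3$. We do not prove it for $w=-1$ or $-2$, where Theorem~\ref{t.count} falls short by the factor $n^\epsilon$. For abelian schemes the relevant statement is the relative Manin--Mumford theorem of Gao and Habegger~\cite{GH}. Its proof uses Galois orbits of torsion points, for which we have no substitute in the case of an abstract variation.

Other proofs of the theorem of \cite{BP} are due to Schnell~\cite{Schnell} (for $w=-1$), to Kato, Nakayama and Usui~\cite{KNU}, and, by o-minimal methods, to Bakker, Brunebarbe, Klingler and Tsimerman~\cite{BBKT}. The theorem was extended to Hodge classes in \cite{BPS}. All of these treat one $\ZZ(n\nu)$ at a time. The non-density theorems of \cite{BU,GZ,Hain,KT,Khelifa} concern components of positive dimension and do not control isolated points. For abelian schemes, Kerr and Tayou~\cite{KT} find the asymptotics of $\ZZ(n\nu)$ on relatively compact subsets of $S$. Degrees of Hodge loci of pure variations are studied by Urbanik~\cite{Urbanik}.

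The work closest to ours is that of Acu\~na, Akman and Kerr~\cite{AAK}, which settles a conjecture of Guilloux and March\'e~\cite{GM}. They consider a non-torsion integral $\nu$ on a quasi-projective $S$, with $\cH$ of type $\{(-1,-2),(-2,-1)\}$. If $S$ is a curve, they prove that $\ZZ_\Q(\nu)$ is finite, and that $\ZZ_\R(\nu)$ is finite when $\cH$ has no fixed part. In higher dimension they prove that $\ZZ_\R(\nu)$ is finite when $\nabla\nu$ is injective at every point. The idea of combining Griffiths transversality with reality, and with o-minimality at the boundary, appears in their paper. Corollary~\ref{c.alg} removes the hypotheses on the Hodge type, the dimension and $\nabla\nu$, and Theorem~\ref{t.degree} makes the finiteness effective.

\subsection*{Overview}
In section~\ref{s.lifts} we describe the three loci in terms of real Hodge lifts and bound the dimension of the set of such lifts. Theorem~\ref{t.main} follows in section~\ref{s.analytic}. In section~\ref{s.curve} we count the zeros of the real regulator on a curve by a curvature computation. Section~\ref{s.degree} converts this count into Theorem~\ref{t.degree}. Sections~\ref{s.growth} and~\ref{s.special} prove Theorems~\ref{t.growth} and~\ref{t.count}. Only these last two sections use the boundedness theorem of~\cite{BP}.

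\subsection*{Notation}
\begin{itemize}
\item[---] $\Delta$ is the unit disk and $\mathfrak h$ is the upper half-plane.
\item[---] Where the local systems have been trivialized, $H\subset V$ are the fibers of $\cH\subset\cV$, and $F(z)$ is the Hodge filtration of $V_\C$ at the point $z$.
\item[---] \emph{Definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We use cell decomposition, uniformly in definable families \cite{vdD}, and we take all cells to be real analytic \cite{vdDM}.
\end{itemize}

\section{Real Hodge lifts on the punctured polydisk}\label{s.lifts}

A \emph{lift} at $s\in S$ is a vector of $\cV_{s,\C}$ which maps to $1$ in \eqref{e.ext}. It is a \emph{Hodge lift} if it lies in $F^0$. Since $w<0$ we have $H_\R\cap F^0=0$, so there is at most one real Hodge lift $v$ at $s$. It exists if and only if $s\in\ZZ_\R(\nu)$. For integral $\nu$, the value $\nu(s)\in H_\C/(F^0H+H_\Z)$ is the difference of an integral lift and a Hodge lift. Hence $n\nu(s)=0$ if and only if $v$ exists and $nv$ is integral.

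\subsection*{Charts}
For $0\le k\le d$, let $\varpi:\mathfrak h^k\times\Delta^{d-k}\to\Delta^{*k}\times\Delta^{d-k}$ be the covering given by $e^{2\pi iz_j}$ in the first $k$ coordinates. Let $I$ be the vertical strip
$$
I=\{z:\ 0\le\re z_j\le1,\ \im z_j\ge1\text{ for }j\le k,\quad |z_j|\le e^{-2\pi}\text{ for }j>k\}.
$$
A \emph{chart} is a map $\phi=\psi\circ\varpi$, where $\psi:\Delta^d\to\bar S$ is holomorphic, $\psi$ restricts to a local biholomorphism $\Delta^{*k}\times\Delta^{d-k}\to S$, and $\psi^*\cV$ has unipotent monodromy. We always trivialize the local system of $\phi^*\cV$.

\begin{lemma}\label{l.charts}
Let $\bar S$ be a ball or a projective manifold, and let $K\subset\bar S$ be compact. Then $K\cap S$ is covered by finitely many sets $\phi(I)$. For each chart, the restrictions of $\phi$ and of $z\mapsto F(z)$ to $I$ are definable.
\end{lemma}

\begin{proof}
By Hironaka's theorem, a neighborhood of $K$ has a proper modification which is an isomorphism over $S$ and on which the complement of $S$ is a normal crossing divisor. Center a coordinate polydisk at each point of the preimage of $K$, and raise the boundary coordinates to a power which makes the monodromy unipotent. The image of the closed polydisk of radius $e^{-2\pi}$ is a neighborhood of the center, so finitely many of these charts suffice.

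By admissibility (\cite{Kashiwara}; see also \cite[\S4]{BBKT}) we have the local normal form
\begin{equation}\label{e.lnf}
F(z)=e^{\sum_{j\le k}z_jN_j}\,\Psi(\varpi(z)).
\end{equation}
Here the $N_j$ are nilpotent, $\Psi$ is a holomorphic map from $\Delta^d$ to a flag variety of $V_\C$, and $\Psi^0$ maps onto $V_\C/H_\C$ at every point. The restriction of $\varpi$ to $I$ is definable, and its image is relatively compact in $\Delta^d$. This gives the second assertion.
\end{proof}

To each chart we attach the definable set
\begin{equation}\label{e.X}
X_\phi=\{(z,v)\in I\times V_\R:\ v\text{ is a lift and }v\in F^0(z)\}.
\end{equation}

\subsection*{Transversality}
The number $\kappa$ arises as follows.

\begin{lemma}\label{l.rank}
Let $M$ be a complex submanifold of dimension $c$ of the domain of a chart. Let $X$ be a definable set of pairs $(z,v)$ such that $z\in M$ and $v$ is a real Hodge lift at $z$. Then the image of $X$ in $V_\R$ has dimension at most $\kappa c$.
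\end{lemma}

\begin{proof}
It suffices to show that $v$ has rank at most $\kappa c$ at each point $(z_0,v_0)$ of each cell of $X$. Choose a holomorphic Hodge lift $e(z)$ near $z_0$ with $e(z_0)=v_0$. By Griffiths transversality, $de$ maps $T_{z_0}M$ complex linearly into $F^{-1}H$. Along a differentiable path $(z(\tau),v(\tau))$ in the cell, starting at $(z_0,v_0)$, the vector $v(\tau)-e(z(\tau))$ lies in $F^0H$ and vanishes at $\tau=0$. Its derivative at $0$ therefore lies in $F^0H$. Hence $v'(0)$ belongs to
$$
R=H_\R\cap\bigl(de(T_{z_0}M)+F^0H\bigr)\subset F^{-1}H\cap\overline{F^{-1}H}.
$$

If $w\le-3$, the right-hand side is zero. In general $R$ injects into a complex subspace of $\Gr_F^{-1}H$ of dimension at most $c$, so $\dim_\R R\le2c$. If $w=-2$, then $R$ lies in $H_\R\cap H^{-1,-1}$, which is a real form of $\Gr_F^{-1}H$. A real basis of $R$ then remains independent over $\C$, so $\dim_\R R\le c$.
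\end{proof}

\subsection*{Boundedness}
The $\mathrm{sl}_2$-splitting attaches to each real mixed Hodge structure $(F,W)$ a real grading $\hat Y_{(F,W)}$ of $W$. It depends continuously on $F$ and commutes with morphisms. If $(F,W)$ is a direct sum of pure structures, it is the grading by weight. See \cite[\S2]{BP}.

\begin{theorem}[{\cite[Corollary 2.34]{BP}}]\label{t.BP}
For an admissible variation and any chart, the function $z\mapsto\hat Y_{(F(z),W)}$ is bounded on $I$.
\end{theorem}

The statement in \cite{BP} has $k=d$. The general case follows by restricting to $\Delta^{*d}$ and using continuity.

For the extension \eqref{e.ext}, fix a real lift $e$. The kernel of $\hat Y_{(F(z),W)}$ contains a unique lift $e+\hat h(z)$, and $\hat Y_{(F(z),W)}e=-w\hat h(z)$. So $\hat h$ is bounded on $I$. If a real Hodge lift exists at $z$, it equals $e+\hat h(z)$. In particular:

\begin{corollary}\label{c.bounded}
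The image of $X_\phi$ in $V_\R$ is bounded.
\end{corollary}

\section{Analyticity of the real zero locus}\label{s.analytic}

We use the definable Remmert--Stein theorem of Peterzil and Starchenko \cite[\S4]{PS}. It says that if $E$ is a definable closed analytic subset of a ball $B$, and $Z$ is a definable closed analytic subset of $B\setminus E$, then the closure of $Z$ in $B$ is analytic.

\begin{proof}[Proof of Theorem~\ref{t.main}]
The assertions are local on $\bar S$. So we may assume that $\bar S$ is a ball and that $K$ is the closure of a smaller concentric ball $B$.

Let $\phi$ be a chart. Since $\kappa=0$, Lemma~\ref{l.rank} shows that the image of $X_\phi$ in $V_\R$ is a definable set of dimension at most zero. It is thus a finite set $\{v_1,\dots,v_l\}$, and
\begin{equation}\label{e.finite}
I\cap\phi^{-1}\ZZ_\R(\nu)=\bigsqcup_{j=1}^l\,\{z\in I:\ v_j\in F^0(z)\}.
\end{equation}
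The union is disjoint because real Hodge lifts are unique. For integral $\nu$, the same formula describes $\ZZ_\Q(\nu)$ if we keep only the rational $v_j$, and $\ZZ(n\nu)$ if we keep only those with $nv_j$ integral.

The condition $v_j\in F^0(z)$ is holomorphic in $z$. Applying \eqref{e.finite} to charts with $k=0$ centered at the points of $S$, we see that $\ZZ_\R(\nu)$ and $\ZZ_\Q(\nu)$ are closed analytic subsets of $S$. We also see that $\ZZ_\Q(\nu)$ and $\ZZ(n\nu)$ are open and closed in $\ZZ_\R(\nu)$.

Now take finitely many charts as in Lemma~\ref{l.charts}. By \eqref{e.finite}, the sets $\ZZ_\R(\nu)\cap B$ and $\ZZ_\Q(\nu)\cap B$ are definable. Their closures in $B$ are therefore analytic. Finally, if $n$ is a common denominator of the rational $v_j$ occurring in these charts, then $\ZZ_\Q(\nu)\cap K=\ZZ(n\nu)\cap K$.
\end{proof}

\begin{remark}
Purity of $\cH$ was used only through the equality $H_\R\cap F^{-1}H=0$. This equality holds for every mixed Hodge structure with weights at most $-3$, by induction on the weight filtration. So Theorem~\ref{t.main} remains true for admissible mixed $\cH$ with such weights.
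\end{remark}

\section{The real regulator on a curve}\label{s.curve}

In this section $S$ is a smooth connected algebraic curve and $w\le-3$. The real regulator is not holomorphic, but it satisfies a Cauchy--Riemann equation whose error term is controlled by the Higgs field. This is enough to count its zeros.

\subsection*{The Hodge metric}
Write $\cH^p$ for the smooth Hodge bundle $\cH^{p,w-p}$, and $\langle\ ,\ \rangle$ for the Hodge metric, taken linear in the first variable. In a local coordinate $t=x+iy$ we have
$$
\nabla_{\partial/\partial t}=D'+\theta,\qquad\nabla_{\partial/\partial\bar t}=D''+\theta^*.
$$
Here $D=D'dt+D''d\bar t$ is a metric connection preserving each $\cH^p$, the operator $\theta$ maps $\cH^p$ to $\cH^{p-1}$, and $\theta^*$ is its adjoint. Since $\nabla$ is real and flat,
\begin{equation}\label{e.flat}
\theta^*\bar h=\overline{\theta h},\qquad[D',D'']=\theta^*\theta-\theta\theta^*.
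\end{equation}
Let $\|\theta\|$ be the operator norm of $\theta$, and let $|\theta_p|$ be the Hilbert--Schmidt norm of its restriction to $\cH^p$. We use three standard facts.
\begin{itemize}
\item[(H1)] On a hyperbolic Riemann surface, $\|\theta\|^2dx\,dy$ is at most $C_0$ times the area form of curvature $-1$, where $C_0$ depends only on the Hodge numbers \cite{GS}. In particular $\|\theta\|=O(1/|t\log|t||)$ at a puncture $t=0$, and $\theta=0$ if $S$ is not hyperbolic.
\item[(H2)] At a puncture with unipotent monodromy, the Hodge norm of a flat section is bounded on the vertical strip by a power of $\im z$ \cite[\S6]{Schmid}.
\item[(H3)] If the local monodromy is unipotent, the Chern forms of the Hodge metric compute the degrees of the canonical extensions \cite[(5.23)]{CKS}. By \eqref{e.flat}, this gives $\deg\bar F^p=\frac1\pi\int_S|\theta_p|^2dx\,dy$.
\end{itemize}

\subsection*{The Cauchy--Riemann equation}
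Locally on $S$, choose a holomorphic Hodge lift $e$ and a flat real lift $v$, and put $f=e-v$. For $w+1\le p\le-1$, let $r^p$ be the component in $\cH^p$ of $\im f=(f-\bar f)/2i$. Another choice of lifts changes $\im f$ by a section of
$$
F^0\cH+\overline{F^0\cH}=\bigoplus_{p\ge0}\cH^p\oplus\bigoplus_{p\le w}\cH^p.
$$
So the $r^p$ are globally defined, and their sum $r$ is the real regulator of $\nu$. We drop its last component and set
$$
u=\sum_{p=w+2}^{-1}r^p .
$$

\begin{lemma}\label{l.reg}
\textup{(a)} The zero set of $u$ is $\ZZ_\R(\nu)$.

\textup{(b)} For $w+2\le p\le-1$ we have $D''r^p=-\theta^*r^{p-1}$. In particular $|D''u|\le\|\theta\|\,|u|$.

\textup{(c)} At a puncture $t=0$, the norm $|u|$ is bounded by a power of $|\log|t||$.
\end{lemma}

\begin{proof}
(a) We have $r^{w+1}=\overline{r^{-1}}$ and $w+2\le-1$, so $u$ and $r$ have the same zeros. Since $\im f$ is real, $r(s)=0$ if and only if $\im f(s)=\im h$ for some $h\in F^0\cH_s$. This says that $e(s)-h$ is a real Hodge lift.

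(b) We have $\nabla_{\partial/\partial\bar t}f=0$ and $\nabla_{\partial/\partial t}f\in F^{-1}\cH$. Hence $\nabla_{\partial/\partial\bar t}\im f$ lies in $\overline{F^{-1}\cH}=\bigoplus_{p\le w+1}\cH^p$. For $w+2\le p\le-1$, its component in $\cH^p$ is $D''r^p+\theta^*r^{p-1}$, which therefore vanishes. The inequality follows because $|r^{w+1}|=|r^{-1}|$.

(c) After a local base change we may assume that the monodromy is unipotent. By \eqref{e.lnf}, we can choose $e$ so that its flat coordinates grow polynomially on the vertical strip. Now apply (H2).
\end{proof}

\subsection*{Curvature}
Away from the zeros of $u$, consider the real $1$-form
$$
\alpha=\im\langle Du,u\rangle/|u|^2 .
$$

\begin{lemma}\label{l.curv}
Write $d\alpha=-2K\,dx\wedge dy$. Then
$$
K\le\sum_{p=w+2}^{-1}|\theta_p|^2\qquad\text{and}\qquad K\le2\|\theta\|^2.
$$
\end{lemma}

\begin{proof}
Put $\xi=u/|u|$, so that $i\alpha=\langle D'\xi,\xi\rangle dt+\langle D''\xi,\xi\rangle d\bar t$. Differentiating, and using $dt\wedge d\bar t=-2i\,dx\wedge dy$, we get
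$$
K=\langle[D',D'']\xi,\xi\rangle+|D''\xi|^2-|D'\xi|^2.
$$
Since $|\xi|=1$, the components of $D'\xi$ and $D''\xi$ along $\xi$ have the same norm. Let $\perp$ denote the projection orthogonal to $u$. By \eqref{e.flat},
\begin{equation}\label{e.K}
K|u|^2=|\theta u|^2-|\theta^*u|^2+|(D''u)^\perp|^2-|(D'u)^\perp|^2.
\end{equation}
The second inequality now follows from Lemma~\ref{l.reg}(b). For the first there are two cases.

Suppose that $w\le-4$. By Lemma~\ref{l.reg}(b), the difference $|D''u|^2-|\theta^*u|^2$ telescopes to $|\theta^*r^{w+1}|^2-|\theta^*r^{-1}|^2$. This is at most $|\theta_{w+2}|^2|r^{-1}|^2$. Thus
$$
K|u|^2\le\sum_{p=w+3}^{-1}|\theta_p|^2|r^p|^2+|\theta_{w+2}|^2\bigl(|r^{w+2}|^2+|r^{-1}|^2\bigr).
$$
As $w+2\ne-1$, the coefficient of each $|\theta_p|^2$ is at most $|u|^2$.

Suppose that $w=-3$. Then $u=r^{-1}$ and $D''u=-\theta^*\bar u=-\overline{\theta u}$. Extend $\xi_1=\xi$ to an orthonormal basis $(\xi_j)$ of $\cH^{-1}$. Then $(\bar\xi_j)$ is an orthonormal basis of $\cH^{-2}$. The matrix $a_{jk}=\langle\theta\xi_j,\bar\xi_k\rangle$ is symmetric, because
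$$
\langle\theta\xi_j,\bar\xi_k\rangle=\langle\xi_j,\overline{\theta\xi_k}\rangle=\langle\theta\xi_k,\bar\xi_j\rangle .
$$
So \eqref{e.K} gives
\[
K\le\sum_{k\ge1}|a_{1k}|^2+\sum_{k>1}|a_{k1}|^2\le|\theta_{-1}|^2.\qedhere
\]
\end{proof}

\subsection*{Counting zeros}
Let $s\in\ZZ_\R(\nu)$, and take for $v$ the flat extension of the real Hodge lift at $s$. We define $\ord_s\nu\ge1$ to be the order of vanishing at $s$ of the class of $f=e-v$ in $\cH/F^0\cH$.

\begin{proposition}\label{p.curve}
If $\ZZ_\R(\nu)\ne S$, then
$$
\sum_{s\in\ZZ_\R(\nu)}\ord_s\nu\le\frac1\pi\int_S\min\Bigl(\sum_{p=w+2}^{-1}|\theta_p|^2,\ 2\|\theta\|^2\Bigr)dx\,dy.
$$
In particular, if the local monodromy is unipotent, the left-hand side is at most $\sum_{p=w+2}^{-1}\deg\bar F^p$.
\end{proposition}

\begin{proof}
By Theorem~\ref{t.main}, the set $\ZZ_\R(\nu)$ is finite. Remove small coordinate disks around its points and around the punctures. By Stokes' theorem,
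$$
\frac1{2\pi}\sum\oint\alpha=\frac1\pi\int K\,dx\,dy,
$$
where the sum runs over the boundary circles, oriented counterclockwise, and the integral is over the complement of the disks. By Lemma~\ref{l.curv}, the right-hand side is at most the bound in the proposition. It remains to estimate the integrals over the circles.

Let $t=0$ be a zero, of order $k$. After changing $e$ by a holomorphic section of $F^0\cH$, we have $f=t^kf_1$ with $f_1$ holomorphic and $f_1(0)\notin F^0$. Dividing the relation $\nabla_{\partial/\partial t}f\in F^{-1}$ by $t^{k-1}$ shows that $f_1(0)\in F^{-1}$. Thus $f_1(0)$ has a non-zero component in $\cH^{-1}$, while its conjugate has no component in $\cH^p$ for $p\ge w+2$. Consequently
$$
u=t^ku_1+\bar t^{\,k}u_2,
$$
with $u_1$ and $u_2$ smooth, $u_1(0)\ne0$ and $u_2(0)=0$. It follows that $\langle Du,u\rangle/|u|^2=k\,dt/t+O(1)$. So $\frac1{2\pi}\oint\alpha$ tends to $k$ as the circle shrinks.

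Let $t=0$ be a puncture. Since $D$ is metric,
$$
\alpha=\im\partial\log|u|^2+2\im\bigl(\langle D''u,u\rangle\,d\bar t\,\bigr)/|u|^2 .
$$
Let $M(\rho)$ be the mean of $\log|u|^2$ on the circle $|t|=\rho$. By Lemma~\ref{l.reg}(b) and (H1),
$$
\oint_{|t|=\rho}\alpha=\pi\rho M'(\rho)+O(1/|\log\rho|).
$$
Suppose that $\rho M'(\rho)\le-\delta<0$ for all small $\rho$. Then $M(\rho)\ge\delta|\log\rho|-O(1)$, which contradicts Lemma~\ref{l.reg}(c). Hence $\limsup_{\rho\to0}\oint_{|t|=\rho}\alpha\ge0$. Shrinking the circles along suitable sequences of radii proves the inequality. The last assertion follows from (H3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.curve}]
If $2g-2+q\le0$, then $\theta=0$ and there are no zeros. Otherwise $S$ has hyperbolic area $2\pi(2g-2+q)$, and Proposition~\ref{p.curve} and (H1) give the bound with $C=4C_0$.

If $\cH$ has type $\{(-1,-2),(-2,-1)\}$, the period domain is the set of complex symmetric matrices of operator norm less than $1$. Given a period map $P$ on $\Delta$, normalized so that $P(0)=0$, we have $\|\theta(0)\|=\|P'(0)\|\le1$ by the Schwarz lemma. The hyperbolic area form at $0$ is $4\,dx\,dy$, so we can take $C_0=1/4$.
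\end{proof}

\begin{example}\label{x.hesse}
Consider the Hesse pencil $E_s:X^3+Y^3+1=sXY$ over $S=\{s\in\C:s^3\ne27\}$. A multiple of the symbol $\{X,Y\}$ defines an admissible normal function $\nu$ for $\cH=H^1(E_s,\Z(2))$, and $\ZZ_\R(\nu)\ne S$; see \cite[\S1.1]{AAK}. The four singular fibers have type $I_3$. So the local monodromy is unipotent and $\deg\bar F^{-1}=1$.

The automorphism $(X,Y)\mapsto(e^{2\pi i/3}X,Y)$ of $E_0$ fixes the symbol up to torsion and has no invariants in $H^1(E_0)$. Hence $\nu(0)$ is torsion. It follows that $\ZZ_\R(\nu)=\{0\}$ and that $\#\ZZ_\R(\nu)=\deg\bar F^{-1}$. This equality persists on every finite cover of $\mathbb P^1$ which is unramified over $0$.
\end{example}

\section{Proof of Theorem~\ref{t.degree}}\label{s.degree}

The bound of Proposition~\ref{p.curve} in terms of Hodge bundles is linear in the class of the curve and does not involve its genus. It is therefore a lower bound for a Seshadri constant, and we can apply the usual volume inequality for such constants (cf.~\cite[\S5.1]{Laz}).

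We need the semipositivity theorem, in the form given in \cite{FFS}: for a polarizable real variation with unipotent local monodromy, the smallest non-zero step of the canonically extended Hodge filtration is a nef vector bundle. Applied to the exterior power of $\cH$ of degree $\operatorname{rank}F^p$, it shows that $\det\bar F^p$ is nef. Hence $\lambda$ is nef.

\begin{lemma}\label{l.seshadri}
Let $\Gamma\subset\bar S$ be an irreducible curve such that $\Gamma\cap S\not\subset\ZZ_\R(\nu)$. Then
$$
\sum_{x\in\Gamma\cap\ZZ_\R(\nu)}\mult_x\Gamma\le\lambda\cdot\Gamma .
$$
\end{lemma}

\begin{proof}
Let $\iota:\tilde\Gamma\to\bar S$ be the normalization. Then $\iota^*\nu$ is admissible on $\iota^{-1}(S)$ with unipotent local monodromy, and the canonical extensions commute with $\iota^*$. By Proposition~\ref{p.curve}, the sum of the orders of $\iota^*\nu$ is at most $\lambda\cdot\Gamma$.

Let $x\in\Gamma\cap\ZZ_\R(\nu)$, with real Hodge lift $v$. Choose a holomorphic Hodge lift $e$ on a neighborhood of $x$ in $S$, with $e(x)=v$. The section $e-v$ vanishes at $x$. So its pullback to a branch of $\Gamma$ at $x$ vanishes to order at least the multiplicity of that branch. Summing over the branches gives the result.
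\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.degree}]
Let $T\subset\bar S$ be the intersection of $d-c$ general members of $|L|$. It is smooth of dimension $c$. By Bertini's theorem, it meets the components of $\ZZ_\R(\nu)$ of codimension $c$ in $N=\deg_c\ZZ_\R(\nu)$ distinct points $x_1,\dots,x_N$ of $S$. Each $x_j$ lies on only one component, so it is an isolated point of $T\cap\ZZ_\R(\nu)$.

Let $\beta:T'\to T$ be the blow-up of these points, with exceptional divisors $E_j$, and put $\lambda'=\beta^*\lambda-\sum_jE_j$. We claim that $\lambda'$ is nef. It is positive on curves contained in some $E_j$. Any other curve is the strict transform of a curve $\Gamma\subset T$, and $\lambda'$ has degree $\lambda\cdot\Gamma-\sum_j\mult_{x_j}\Gamma$ on it. If $\Gamma$ contains no $x_j$, this is non-negative because $\lambda$ is nef. If $\Gamma$ contains some $x_j$, then $\Gamma\cap S\not\subset\ZZ_\R(\nu)$, since $x_j$ is isolated, and Lemma~\ref{l.seshadri} applies. This proves the claim.

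By Kleiman's theorem \cite[Theorem 1.4.9]{Laz}, a nef class has non-negative top self-intersection. Therefore
\[
0\le(\lambda')^c=\lambda^c\cdot L^{d-c}-N.\qedhere
\]
\end{proof}

\section{Zero loci of linear combinations}\label{s.growth}

From now on $w<0$ is arbitrary, $\bar S$ is projective, and the normal functions we start from are integral.

\begin{proof}[Proof of Theorem~\ref{t.growth}]
Let $\cV$ be the extension of $\Z(0)$ by $\cH^{\oplus m}$ defined by $(\nu_1,\dots,\nu_m)$. For $a\in\R^m$, let $\cV_a$ be its push-out along the map $\cH^{\oplus m}_\R\to\cH_\R$ given by $a$. If $a\in\Z^m$, this is the real extension attached to $\nu_a=\sum a_j\nu_j$.

Cover $S$ by finitely many sets $\phi(I)$, using charts for $\cV$. In each chart fix an integral lift $e\in V$, and use it to identify the fiber of every $\cV_a$ with $H_\R\oplus\R e$. The Hodge filtration $F_a(z)$ of $\cV_a$ is then a definable function of $(z,a)\in I\times\R^m$.

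Embed $\bar S$ in projective space by $L$. For a linear subspace $P$ of codimension $d-c$, put
$$
X_{a,P}=\{(z,h)\in I\times H_\R:\ \phi(z)\in P,\ e+h\in F_a^0(z)\},
$$
and let $B_{a,P}$ be its image in $H_\R$. These sets form definable families. So there is an integer $M$, independent of $a$ and $P$, with the following two properties. Each fiber of $X_{a,P}\to B_{a,P}$ has at most $M$ connected components. Also, $B_{a,P}$ is a union of at most $M$ cells, in the coordinates given by a basis of $H_\Z$.

Let $e+\hat h(z)$, with $\hat h=(\hat h_1,\dots,\hat h_m)$, be the lift in $V$ killed by $\hat Y_{(F(z),W)}$. The grading $\hat Y$ commutes with the morphism $\cV\to\cV_a$. So $h=\sum a_j\hat h_j(z)$ for every $(z,h)\in X_{a,P}$. By Theorem~\ref{t.BP}, the coordinates of the points of $B_{a,P}$ are therefore bounded by $C_1|a|$, with $C_1$ independent of $a$ and $P$.

Now fix $a\in\Z^m$. The set $\ZZ(\nu_a)$ is algebraic by \cite{BP}. For general $P$, the intersection $S\cap P$ is smooth of dimension $c$, and $\ZZ(\nu_a)\cap P$ has at least $\deg_c\ZZ(\nu_a)$ isolated points. By Lemma~\ref{l.rank}, $\dim B_{a,P}\le\kappa c$. A cell of dimension $j$ is mapped injectively to $\R^j$ by some coordinate projection. Hence
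$$
\#(B_{a,P}\cap H_\Z)\le M(2C_1|a|+1)^{\kappa c}.
$$

An isolated point of $\ZZ(\nu_a)\cap P$ has the form $\phi(z)$ in one of the charts, with $(z,h)\in X_{a,P}$ and $h\in H_\Z$. The whole fiber of $X_{a,P}$ over $h$ is mapped into $\ZZ(\nu_a)\cap P$ by the locally injective map $\phi$. So $z$ is isolated in this fiber. Each chart thus accounts for at most $M^2(2C_1|a|+1)^{\kappa c}$ isolated points, and the theorem follows.
\end{proof}

\section{Special subvarieties}\label{s.special}

The proof of Theorem~\ref{t.count} follows the geometric half of the strategy of Pila and Zannier~\cite{PZ}. Rational Hodge lifts lie on few semialgebraic pieces, and functional transcendence turns each piece into a $\nu$-special subvariety. Related uses of Ax--Schanuel theorems for normal functions and mixed variations can be found in \cite{BU,GZ,Khelifa}.

\subsection*{Monodromy}
Let $T$ be a smooth connected quasi-projective variety carrying an integral admissible extension \eqref{e.ext}. Let $V$ be the fiber at a base point, and let $G\subset\mathrm{GL}(V_\Q)$ be the Zariski closure of the monodromy group. For $h\in H$, let $t_h$ be the automorphism of $V$ which fixes $H$ and adds $h$ to every lift. The elements of $G$ which act trivially on $H$ are the $t_h$ with $h$ in a certain rational subspace $U\subset H$. They form a connected normal subgroup of $G$. In particular $U$ depends only on the identity component $G^\circ$.

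\begin{lemma}\label{l.monodromy}
The space $U$ is the fiber of a subvariation $\cU\subset\cH_\Q$. If $\nu$ is torsion at some point of $T$, then $\cV_\Q/\cU$ has a global flat rational Hodge lift.
\end{lemma}

\begin{proof}
The space $U$ is stable under monodromy. At a Hodge generic point, $G^\circ$ is normal in the Mumford--Tate group of $\cV$, by Andr\'e's theorem \cite[Theorem 1]{Andre}. An element $\gamma$ of that group conjugates $t_h$ to $t_{\gamma h}$, so it preserves $U$. Thus $\cU$ is a Hodge substructure at a dense set of points, and hence everywhere.

The action of $G$ on $V/U$ factors through the image of $G$ in $\mathrm{GL}(H)$. This image is reductive, by Deligne's semisimplicity theorem. So the monodromy invariant part $\mathcal C$ of $\cV_\Q/\cU$ maps onto $\Q(0)$. By the theorem of the fixed part \cite[(4.19)]{SZ}, $\mathcal C$ is a constant subvariation of mixed Hodge structure. Choose a subvariation $\mathcal K$ of the polarizable variation $\cH_\Q/\cU$ complementary to its fixed part. Then $\cV_\Q/\cU=\mathcal C\oplus\mathcal K$.

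At a torsion point there is a rational Hodge lift. Its component in $\mathcal K$ is zero, because $\mathcal K$ has negative weight. So it lies in $\mathcal C$, and it extends to a flat Hodge lift over $T$.
\end{proof}

\subsection*{Ax--Schanuel}
Give the vector bundle $\cV$ its canonical algebraic structure, for which $\nabla$ and the $F^p$ are algebraic. In the bundle of isomorphisms $\cV_y\to V_\C$, parallel transport traces out a leaf $\cL$ through the identity. Its Zariski closure $\Omega$ is a $G(\C)$-torsor over $T$, foliated by the translates of $\cL$ \cite[\S2]{BT}.

\begin{theorem}[Bakker--Tsimerman {\cite[Theorem 1.3]{BT}}]\label{t.AS}
Let $Z\subset\Omega$ be an irreducible algebraic subvariety. Let $M$ be an irreducible component of $Z\cap\cL$ whose image in $T$ is Zariski dense. Then $\dim Z-\dim M\ge\dim G$.
\end{theorem}

\begin{proposition}\label{p.special}
Let $\phi$ be a chart, let $\Sigma$ be a connected real analytic manifold, and let $(z,v):\Sigma\to X_\phi$ be a real analytic map. Suppose that $v$ has rank $k$ everywhere and that $v(\Sigma)$ lies in a semialgebraic set of dimension $k$. Let $Y$ be the Zariski closure of $\phi(z(\Sigma))$ in $S$. If $Y$ meets $\ZZ_\Q(\nu)$, then $Y$ is $\nu$-special.
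\end{proposition}

\begin{proof}
Under any real analytic map to a variety, the image of $\Sigma$ has irreducible Zariski closure, and every non-empty open subset of $\Sigma$ gives the same closure. So $Y$ is irreducible, and we may shrink $\Sigma$ freely.

Let $\tilde Y\to Y$ be a projective resolution which is an isomorphism over $Y_{\rm reg}$. It contains a torsion point. Lemma~\ref{l.monodromy} gives a subvariation $\cU$ on $\tilde Y$ modulo which $\nu$ is torsion. We must show that $F^{-1}\cU=\cU$ and that the torsion points are Zariski dense in $Y$.

Let $B\subset V_\C$ be the Zariski closure of $v(\Sigma)$. It has dimension $k$. After shrinking $\Sigma$, we may assume that $(\phi\circ z,v)$ takes values in $Y_{\rm reg}\times B$, and in fact in the smooth locus $T$ of the Zariski closure of its image. Pull $\cV$ back to $T$. Take a base point in the image of $\Sigma$, and identify the fiber there with $V$ by means of the chart. The map $T\to\tilde Y$ is dominant, so the image of $\pi_1(T)$ in $\pi_1(\tilde Y)$ has finite index. Hence the group $G$ attached to $T$ contains $t_h$ for every $h\in U_\C$.

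Write the points of the torsor $\Omega\to T$ as triples $(y,b,p)$, with $(y,b)\in T$ and $p:\cV_y\to V_\C$. The chart gives a local flat trivialization $p_y$ of $\cV$, and with it a real analytic map $\tau:\Sigma\to\cL$. Let $Z\subset\Omega$ be the Zariski closure of $\tau(\Sigma)$. The algebraic condition
\begin{equation}\label{e.condition}
p^{-1}(b)\in F^0\cV_y
\end{equation}
holds on $\tau(\Sigma)$, and therefore on $Z$.

Near a point of $\tau(\Sigma)$, write $p=g\circ p_y$ with $g\in G(\C)$. The level sets of the holomorphic map $g$ are the local leaves of an algebraic foliation of $\Omega$. Choose a dense Zariski open subset $Z^\circ$ of $Z_{\rm reg}$ on which $b$ takes values in $B_{\rm reg}$ and on which the tangent spaces of $Z$ meet those of the leaves in constant dimension. Shrink $\Sigma$ so that $\tau(\Sigma)\subset Z^\circ$, and let $\sigma\in\Sigma$ be arbitrary. We claim that
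\begin{equation}\label{e.submersion}
(g,b):Z\to G(\C)\times B\quad\text{is a submersion at }\tau(\sigma).
\end{equation}

Indeed, $g|_Z$ has constant rank near $\tau(\sigma)$. So its fiber $M$ over the identity is locally a complex manifold, and it is the germ of $Z\cap\cL$. It contains the image of a neighborhood of $\sigma$, so it has Zariski dense image in $T$. By Theorem~\ref{t.AS}, the rank $\dim Z-\dim M$ of $g|_Z$ is at least $\dim G$. Thus $g|_Z$ is a submersion. Moreover, the complex vector space $db(T_{\tau(\sigma)}M)$ contains $dv(T_\sigma\Sigma)$, which is a $k$-dimensional real subspace of $V_\R$. It therefore has complex dimension at least $k=\dim B$. This proves \eqref{e.submersion}.

Choose a local holomorphic section of $(g,b)$ through $\tau(\sigma)$, and evaluate it at $(t_{-h},v(\sigma))$ for small $h\in U_\C$. We obtain a holomorphic map $h\mapsto y(h)\in Y_{\rm reg}$ with $y(0)=\phi(z(\sigma))$. By \eqref{e.condition}, in the flat trivialization,
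\begin{equation}\label{e.moving}
v(\sigma)+h\in F^0\cV_{y(h)}.
\end{equation}
Differentiate \eqref{e.moving} at $h=0$. Griffiths transversality gives $U_\C\subset F^{-1}$, and so $F^{-1}\cU=\cU$.

The image of $v(\sigma)$ in $V/U$ is a real Hodge lift. By uniqueness it is the rational lift of Lemma~\ref{l.monodromy}. So rational vectors are dense in $v(\sigma)+U_\R$. By \eqref{e.moving}, $\phi(z(\sigma))$ is then a limit of points of $Y\cap\ZZ_\Q(\nu)$. Since $\sigma$ was arbitrary, $Y\cap\ZZ_\Q(\nu)$ is Zariski dense in $Y$.
\end{proof}

\subsection*{Counting}
We use the Pila--Wilkie theorem in the following form \cite[Theorem 3.6]{Pila}. Let $B\subset\R^l$ be definable and let $\epsilon>0$. Then there are finitely many definable families of subsets of $B$, whose members are called \emph{blocks}, with two properties. Each block is a connected $C^1$ submanifold of $\R^l$ contained in a semialgebraic set of the same dimension. The rational points of $B$ of height at most $n$ lie on $O(n^\epsilon)$ blocks.

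\begin{proof}[Proof of Theorem~\ref{t.count}]
Cover $S$ by finitely many sets $\phi(I)$. Decompose each $X_\phi$ into cells, placing first the coordinates on $V_\R$ given by an integral basis. It suffices to treat the torsion points which come from one cell $X$. Its image $B$ in $V_\R$ is a cell, and there is a real analytic isomorphism $X\cong B\times(0,1)^j$ over $B$.

Let $(z,v)\in X$, and suppose that $\nu(\phi(z))$ has order at most $n$. Then $v$ is rational with denominator at most $n$. By Corollary~\ref{c.bounded} it has height $O(n)$. So all such $v$ lie on $O(n^\epsilon)$ blocks of $B$.

Let $W$ be one of these blocks, of dimension $k$. It is a union of cells whose number is bounded independently of $W$ and $n$. Let $W_1,\dots,W_l$ be those of dimension $k$. Their union is dense in $W$, because $W$ is a manifold. Let $Y_i$ be the Zariski closure of the image in $S$ of $\Sigma_i=W_i\times(0,1)^j$. By continuity, the image of $W\times(0,1)^j$ lies in $Y_1\cup\dots\cup Y_l$.

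Discard those $Y_i$ which do not meet $\ZZ_\Q(\nu)$. The others are $\nu$-special, by Proposition~\ref{p.special} applied to $\Sigma_i$. As $W$ varies, we obtain $O(n^\epsilon)$ subvarieties which are $\nu$-special and contain all the torsion points in question.
\end{proof}

\end{document}
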